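\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\ncrk}{ncrk}
\DeclareMathOperator{\pcrk}{pcrk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\RIT}{\textrm{RIT}}
\newcommand{\NCRANK}{\textrm{ncRANK}}
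\newcommand{\SING}{\textrm{SINGULAR}}

\title{An Oblivious Reduction from Noncommutative Rank to Ordinary Rank
over Every Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the problem $\NCRANK$ of finding the rank of an $n\times n$
linear matrix in $m$ noncommuting variables, and the identity testing
problem $\RIT$ for noncommutative rational formulas. Arvind and Joglekar
reduced both problems, in $\NC$, to bivariate $\NCRANK$. Since then
$\NCRANK$ has been placed in $\NC$, and polynomial-size hitting sets have
been found over $\Q$. We prove the following.
\begin{enumerate}
\item Over \emph{every} field, one explicit substitution of $d\times d$
matrices preserves the noncommutative rank of all $n\times n$ linear
matrices exactly. Here $d\le 2n^2+2$, \emph{independently of $m$}, and the
entries depend on five commuting parameters. This gives polynomial-size
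hitting sets for linear matrices and for rational formulas in every
characteristic. Over $\Q$ and over each finite field, it gives a single
hitting point, and logspace many-one reductions from $\NCRANK$ and $\RIT$
to ordinary rank.
\item The same substitution works when the coefficients lie in a skew
field. As a consequence, the rank of a linear matrix in $k$ mutually
commuting groups of noncommuting variables, and the equivalence of weighted
$k$-tape automata, can be computed deterministically in time
$(kmn)^{O(k)}$, and in $\NC$ for fixed $k$. The previous exponent was
$2^{O(k\log k)}$.
\end{enumerate}
\end{abstract}

\section{Introduction}

This paper is about two problems in noncommutative computation. In
$\NCRANK$ the input is an $n\times n$ \emph{linear matrix}
$A=A_0+\sum_{i=1}^m A_ix_i$ over a field $\F$, and the output is its rank
$\ncrk(A)$ over the free skew field. We write $\SING$ for the question
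whether $\ncrk(A)<n$. In $\RIT$ the input is a formula with addition,
multiplication and inversion gates, and the question is whether it computes
zero. Hrube\v{s} and Wigderson \cite{HW15} reduced $\RIT$ to $\SING$.
Deterministic polynomial-time algorithms were then found by Garg et
al.\ \cite{GGOW20} and by Ivanyos et al.\ \cite{IQS17,IQS18}. Derksen and
Makam \cite{DM17} showed that substituting \emph{generic} matrices of
dimension about $n$ determines the rank. Garg et al.\ asked for explicit
substitutions, that is, for a black-box algorithm.

Arvind and Joglekar \cite{AJ24} took up the parallel complexity of these
problems. Using Cohn's embedding theorem \cite{Co90}, they gave $\NC$
reductions from the multivariate problems to the bivariate ones. They also
gave an $\NC$-Turing reduction from $\RIT$ to bivariate $\NCRANK$.

\paragraph{Parallel and Black-Box Algorithms}
Two later results have changed the picture. Chatterjee, Ghosh, Gurjar, Raj
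and Thierauf \cite{CGGRT26} proved that bipartite matching and $\NCRANK$
are in $\NC$ (see also \cite{KS26}). By \cite{AJ24}, this puts $\RIT$ in
$\NC$ as well. On the black-box side, a manuscript of OpenAI \cite{OAI26b}
constructs polynomial-size hitting sets for rational formulas and linear
matrices over $\Q$, improving the quasipolynomial bound of \cite{ACM24a}.
That proof is carried out in characteristic zero. Its test matrices have
dimension of order $m^3n^2$, even before a root of unity is eliminated. For
formulas and branching programs without inversions, see
\cite{OAI26a,BLMSSS26,Lu26}.

\paragraph{Partially Commuting Variables}
Suppose the variables come in $k$ groups, and variables from different
groups commute. For $k=1$ the rank problem is $\NCRANK$. With one variable
per group it is Edmonds' commutative problem. It also contains the
equivalence problem for weighted $k$-tape automata \cite{HK91}, for which
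Worrell \cite{Wo13} gave a randomized polynomial-time algorithm when $k$ is
fixed. Arvind, Chatterjee and Mukhopadhyay \cite{ACM24b} solved both
problems deterministically over $\Q$, by a sequential algorithm running in
time $(mn)^{2^{O(k\log k)}}$.

\subsection{Overview of the results and their proofs}

The reduction of \cite{AJ24} substitutes polynomials in two free variables
for the $x_i$. We substitute explicit matrices, so that no noncommuting
variable is left. The substitution is \emph{oblivious}: it depends on $m$,
$n$ and the field, but not on the input matrix.

\begin{itemize}
\item[1.] Our main result is Theorem~\ref{thm-main}. Let $\F$ be any field
and let $d>2n^2$ be invertible in $\F$, so that one of $2n^2+1$ and
$2n^2+2$ will do. Let $\omega$ be a primitive $d$-th root of unity. We give
explicit $d\times d$ matrices $T_1,\ldots,T_m$ over
$\F(\omega)(q,\gamma,z,\xi,\eta)$ such that
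\[
\rank\Big(A_0\otimes I_d+\sum_{i=1}^m A_i\otimes T_i\Big)=d\cdot\ncrk(A)
\]
for every $n\times n$ linear matrix $A$ over $\F$. Compared with
\cite{OAI26b}, the characteristic is arbitrary and the dimension no longer
depends on the number of variables. The theorem also allows the $A_i$ to
have entries in a skew field.

\item[2.] Specializing the parameters gives, over every field, hitting sets
of polynomial size and dimension $O(n^2)$ (Theorem~\ref{thm-list}). For
rational formulas of size $s$ the dimension is $O(s^2)$
(Theorem~\ref{thm-rit}). To our knowledge, no polynomial-size hitting set
for rational formulas had been given in positive characteristic. Over $\Q$
and over finite fields a single point of polynomial dimension suffices
(Theorem~\ref{thm-point}). The reductions of \cite{AJ24} then become
logspace many-one reductions to ordinary rank. Membership in $\NC$ is, of
course, due to \cite{CGGRT26}.

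\item[3.] For $k$ groups of variables, the tensor product of $k$ copies of
our substitution preserves rank (Lemma~\ref{lem-pc}). This brings the
running time of \cite{ACM24b} down to $(kmn)^{O(k)}$, extends it to finite
fields, and gives $\NC$ algorithms for fixed $k$ (Theorem~\ref{thm-pc}).
\end{itemize}

The proof of the main result has two steps. The first is
Lemma~\ref{lem-key}, on the Hankel matrices with entries
$z^i/(1-\gamma^iq^{a+b+1})$. A kernel vector of the substituted matrix is a
Pad\'e approximant to a certain power series. This series satisfies a
difference equation with a \emph{single} pole, however many variables there
are. Iterating the equation produces a subspace that all the $A_i$ shrink.
The argument uses no determinants, which is why it works over skew fields.
It is modelled on the zero estimates of transcendence theory \cite{Sh89},
and it is a relative of the folded Wronskian arguments of
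\cite{GK16,CGGRT26}. This lemma is the main new ingredient.

The second step rounds an approximately correct rank to the exact one by
lifting the matrices into a cyclic division algebra. This device is due to
Ivanyos, Qiao and Subrahmanyam \cite{IQS17}. The plan of applying it to a
fixed rectangular test, and afterwards eliminating the root of unity, is
that of \cite{OAI26b}. In item~3 we treat all groups but one as
coefficients from a skew field, as is done in \cite{ACM24b}.

\section{Preliminaries}

We fix notation and collect the standard facts that we use. Throughout,
$\F$ and $\E$ are commutative fields and $\K$ is a skew field. Vector
spaces over $\K$ are right vector spaces of columns, and matrices act on
the left. We write $\M_e(\K)$ for the ring of $e\times e$ matrices.

\paragraph{Noncommutative Rank}
Let $A=A_0+\sum_{i=1}^mA_ix_i$ with $A_i\in\M_n(\K)$. For a subspace $U$
put
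\[
\cA U=\sum_{i=0}^mA_iU,\qquad \df(U)=\dim U-\dim\cA U,\qquad
\nu(A)=n-\max_U\df(U).
\]
We call $U$ \emph{shrunk} if $\df(U)>0$. The same terminology applies to
rectangular $A_i$. Matrices smaller than $n\times n$ are otherwise padded
with zeros.

\begin{fact}[\cite{FR04,IQS18}]\label{fact-fr}
If $\K=\F$ is commutative then $\ncrk(A)=\nu(A)$, and this number does not
change when $\F$ is extended.
\end{fact}

For a tuple $C=(C_1,\ldots,C_m)$ of $e\times e$ matrices we write
$A(C)=A_0\otimes I_e+\sum_{i=1}^mA_i\otimes C_i$. If $A$ is over $\F$ and
$C$ is over an extension of $\F$, we say that $C$ is \emph{faithful} for
$A$ when $\rank A(C)=e\cdot\ncrk(A)$.

\begin{lemma}\label{lem-shrunk}
Let $A$ be an $n\times n$ linear matrix over $\K$.
\begin{enumerate}
\item[(a)] There are invertible $P,Q\in\M_n(\K)$ such that the matrices
$PA_iQ$ have a common $a\times b$ zero block with $a+b=2n-\nu(A)$.
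\item[(b)] Some subspace of $\K^n$ of dimension $\nu(A)$ contains no shrunk
subspace.
\end{enumerate}
\end{lemma}

A matrix of order $ne$ with an $ae\times be$ zero block has rank at most
$(2n-a-b)e$. So (a) shows that $\rank\sum_{i=0}^m A_i\otimes B_i\le e\,\nu(A)$
for any $e\times e$ matrices $B_i$ whose entries commute with $\K$.

\paragraph{Skew Fields}
All indeterminates other than the $x_i$ are central. For a finite list
$\bar z$ of them, $\K[\bar z]$ is an Ore domain, and $\K(\bar z)$ denotes
its skew field of fractions \cite{Co06}. A \emph{skew subfield} of a ring is
a subring, with the same identity, that is a skew field.

\begin{fact}\label{fact-skew}\hfill
\begin{enumerate}
\item[(a)] A square matrix over $\K[\bar z]$ whose lexicographically lowest
nonzero coefficient is an invertible matrix is invertible over
$\K(\bar z)$. Substituting central elements for $\bar z$ does not increase
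the rank of a matrix over $\K[\bar z]$.
\item[(b)] Let $\K'$ be a skew subfield of $\M_e(\K)$. A matrix of rank $r$
over $\K'$ has rank $er$ as a block matrix over $\K$. The inclusion extends
to $\K'(\bar z)\subseteq\M_e(\K(\bar z))$.
\end{enumerate}
\end{fact}

Lemma~\ref{lem-shrunk} and Fact~\ref{fact-skew} are routine, and we prove
them in the appendix.

\paragraph{Rational Formulas}
A rational formula $\Phi$ is a tree with leaves labelled by variables or
scalars, and with gates $+$, $\times$ and inversion. Its size is its number
of nodes, and $\Phi_g$ is the subformula rooted at $g$. It is \emph{defined}
at a tuple from an $\F$-algebra if only invertible elements get inverted
during the evaluation. It is \emph{correct} if it is defined at
$(x_1,\ldots,x_m)$ in the free skew field, and $\hat\Phi$ then denotes its
value \cite{HW15}. The problem $\RIT$ asks whether $\hat\Phi=0$ for a
correct $\Phi$.

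\paragraph{Complexity}
Statements about bit complexity concern $\Q$ or a fixed finite field. The
rank of a scalar matrix is computable in $\NC^2$ \cite{Mu87}, and iterated
sums and products of rational numbers are computable in logspace
\cite{HAB02}.

\section{The Reduction from $\NCRANK$ to Ordinary Rank}\label{sec-main}

In this section $\K$ is a skew field whose center contains two
\emph{multiplicatively independent} nonzero elements $q,\gamma$. This means
that $q^a\gamma^b\ne1$ for all $(a,b)\in\Z^2\setminus\{(0,0)\}$. For
$0\le i\le m$ define the $p\times r$ matrix $H_i^{p,r}$ over $\K(z)$ by
\begin{equation}\label{eq-H}
H_i^{p,r}[a,b]=\frac{z^i}{1-\gamma^iq^{a+b+1}},\qquad 0\le a<p,\quad 0\le b<r.
\end{equation}
We first show that these matrices nearly preserve rank, and then we remove
the error.

\subsection{A Hankel substitution with small loss}

\begin{lemma}\label{lem-key}
Let $A_0,\ldots,A_m\in\K^{n\times n_0}$ with $n_0\le n$, and suppose that no
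subspace of $\K^{n_0}$ is shrunk. If $p\ge r+2n$, then
$\sum_{i=0}^mA_i\otimes H_i^{p,r}$ has trivial kernel over $\K(z)$.
\end{lemma}

\begin{proof}
Let $t$ be a new indeterminate, and put
\[
L_j=\sum_{i=0}^m\frac{A_iz^i}{1-\gamma^iq^j},\qquad
L=\sum_{j\ge1}L_jt^j,\qquad
G=\frac{t}{1-t}\sum_{i=0}^mA_iz^i .
\]
Let $\sigma$ be the automorphism of $\K(z,t)\subseteq\K(z)((t))$ that fixes
$\K$ and sends $z\mapsto\gamma z$ and $t\mapsto qt$. It acts on Laurent
series term by term, and on matrices entry by entry. Comparing coefficients
of $t^j$ gives
\begin{equation}\label{eq-diff}
L-\sigma L=G.
\end{equation}

Up to a permutation of rows and columns, the matrix in the statement is the
block Hankel matrix $(L_{a+b+1})_{a<p,\,b<r}$. Suppose that it has a nonzero
kernel vector $(y_0,\ldots,y_{r-1})$, with $y_b\in\K(z)^{n_0}$. Put
$f_0=\sum_by_bt^{r-1-b}$. For $0\le a<p$, the coefficient of $t^{r+a}$ in
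$Lf_0$ is $\sum_bL_{a+b+1}y_b=0$. Hence there is $g_0\in\K(z)[t]^n$ such
that
\[
Lf_0\equiv g_0\pmod{t^{p+r}},\qquad \deg_tf_0\le r-1,\qquad\deg_tg_0\le r-1 .
\]

Define an additive map on $\K(z,t)^{n_0}\oplus\K(z,t)^n$ by
\[
\Psi(f,g)=(\sigma f,\ \sigma g+G\,\sigma f).
\]
It satisfies $\Psi(wc)=\Psi(w)\sigma(c)$ for $c\in\K(z,t)$. Let
$w_j=(f_j,g_j)=\Psi^j(f_0,g_0)$. Induction on $j$, using \eqref{eq-diff} for
the last assertion, gives
\begin{equation}\label{eq-iter}
f_j=\sigma^jf_0,\qquad
g_j=\sigma^jg_0+\Big(\sum_{l<j}\sigma^lG\Big)f_j,\qquad
Lf_j-g_j=\sigma^j(Lf_0-g_0).
\end{equation}
Let $W$ be the $\K(z,t)$-span of all the $w_j$, and let $h=\dim W$. Then
$\Psi W\subseteq W$. As soon as one $w_j$ lies in the span of its
predecessors, that span is $\Psi$-stable. Therefore $w_0,\ldots,w_{h-1}$ is a
basis of $W$.

\begin{claim}\label{clm-const}
There are subspaces $0\ne U\le\K^{n_0}$ and $V\le\K^n$ whose
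$\K(z,t)$-spans are $\{f:(f,g)\in W\text{ for some }g\}$ and
$\{g:(0,g)\in W\}$, respectively.
\end{claim}

Both displayed spaces are $\sigma$-stable, and the first contains
$f_0\neq0$. It suffices to show that a $\sigma$-stable subspace is spanned by
vectors with entries in $\K$. Clearing denominators on the right, we see
that it is spanned by polynomial vectors. Let $f=\sum_{a,b}c_{ab}z^at^b$ be
one of them. Then $\sigma^jf=\sum_{a,b}c_{ab}z^at^b(\gamma^aq^b)^j$, and the
central elements $\gamma^aq^b$ are distinct. Inverting a Vandermonde matrix
shows that each $c_{ab}$ lies in the subspace. This proves the claim.

\begin{claim}\label{clm-AUV}
$\cA U\subseteq V$.
\end{claim}

Let $y\in U$, and choose $g$ with $(y,g)\in W$. Subtracting $\Psi(y,g)$ shows
that $g-\sigma g-Gy$ lies in the span of $V$. Let $\phi$ be any row vector
over $\K$ with $\phi V=0$. Then $\theta=\phi g\in\K(z,t)$ satisfies
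\[
\theta-\sigma\theta=\frac{t}{1-t}\,\alpha,\qquad\text{where }
\alpha=\sum_{i=0}^m(\phi A_iy)z^i .
\]
We must show that $\alpha=0$.

For $j\in\Z$, divisibility by the central polynomial $t-q^j$ defines a
valuation $\ord_j$ on $\K(z)[t]$, and hence on $\K(z,t)$. Since
$\sigma(t-q^{j+1})=q(t-q^j)$, we have
$\ord_j(\sigma\theta)=\ord_{j+1}(\theta)$. The $q^j$ are distinct, so the
set $J=\{j:\ord_j(\theta)<0\}$ is finite.

Suppose that $\alpha\ne0$. Then $\ord_j(\theta-\sigma\theta)<0$ holds exactly
for $j=0$. In particular $J\ne\emptyset$. At $j=\max J$ the function
$\theta$ has a pole and $\sigma\theta$ does not, so $\max J=0$. At
$j=\min J-1$ the function $\sigma\theta$ has a pole and $\theta$ does not, so
$\min J=1$. This is impossible. Thus $\phi A_iy=0$ for all $i$ and all such
$\phi$, which proves the claim.

\medskip
Put $u=\dim U$ and $v=\dim V$, so that $h=u+v$. As $U$ is not shrunk,
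Claim~\ref{clm-AUV} gives $v\ge u\ge1$. We finish by counting dimensions over
$\K(z)$.

Let $\Theta=\prod_{l=0}^{h-2}(1-q^lt)$. By \eqref{eq-iter}, for $j<h$ the
vector $f_j$ is a polynomial in $t$ of degree at most $r-1$, the vector
$\Theta g_j$ is a polynomial in $t$ of degree at most $r+h-2$, and
$Lf_j\equiv g_j\pmod{t^{p+r}}$. Let $\mathcal S$ be the $\K(z)$-span of the
vectors $w_jt^e$ with $0\le j<h$ and $0\le e<p$. It has dimension $hp$.
Consider the projection $(f,g)\mapsto f$ on $\mathcal S$.
\begin{itemize}
\item Every $f$ in the image has degree at most $p+r-2$, and its
coefficients lie in the $\K(z)$-span of $U$. So the image has dimension at
most $u(p+r-1)$.
\item If $(0,g)\in\mathcal S$, then $\Theta g$ has degree at most $p+r+h-3$
and is divisible by $t^{p+r}$. Its coefficients lie in the $\K(z)$-span of
$V$. So the kernel has dimension at most $v(h-2)$.
\end{itemize}
Therefore $(u+v)p\le u(p+r-1)+v(h-2)$, that is, $vp\le u(r-1)+v(h-2)$. Since
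$u\le v$ and $h\le2n$, we get $p\le r+2n-3$. This contradicts the
hypothesis.
\end{proof}

\begin{lemma}\label{lem-approx}
Let $A$ be an $n\times n$ linear matrix over $\K$, and let $d>2n$. Then
\[
\rank\sum_{i=0}^mA_i\otimes H_i^{d,d}\ \ge\ (d-2n)\,\nu(A).
\]
\end{lemma}

\begin{proof}
Let the columns of the $n\times\nu(A)$ matrix $B$ be a basis of the subspace
in Lemma~\ref{lem-shrunk}(b). By Lemma~\ref{lem-key}, the matrix
$\sum_iA_iB\otimes H_i^{d,d-2n}$ has full column rank $(d-2n)\nu(A)$. It is
obtained from $\sum_iA_i\otimes H_i^{d,d}$ by a right multiplication.
\end{proof}

\subsection{From approximate rank to exact rank}

Suppose that the center of a skew field $\K'$ contains a primitive $d$-th
root of unity $\omega$. Index rows and columns by $\Z/d\Z$. Let $\Sigma$ be
the permutation matrix with $\Sigma[a,a+1]=1$, and put
\[
X=\xi\cdot\diag(1,\omega,\ldots,\omega^{d-1}),\qquad Y=\eta\cdot\Sigma .
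\]
The \emph{lift} of $B\in\M_d(\K')$ is the following matrix over
$\K'[\xi,\eta]$:
\begin{equation}\label{eq-lift}
B^\uparrow=\sum_{e,j=0}^{d-1}\Big(\frac1d\sum_{c=0}^{d-1}\omega^{-ce}B[c,c+j]\Big)X^eY^j .
\end{equation}
The next lemma is the rounding device of \cite{IQS17}, with skew
coefficients allowed. Its proof is in the appendix.

\begin{lemma}\label{lem-lift}
Setting $\xi=\eta=1$ in $B^\uparrow$ gives $B$. There is a skew subfield of
$\M_d(\K'(\xi,\eta))$ that contains all lifts and all scalar matrices $cI$
with $c\in\K'$.
\end{lemma}

Assume now that $\omega$ lies in the center of $\K$, and take $\K'=\K(z)$.
Our substitution $T=(T_1,\ldots,T_m)$ is defined by
\[
R_i=(H_i^{d,d})^\uparrow\quad(0\le i\le m),\qquad T_i=R_0^{-1}R_i\quad(1\le i\le m).
\]
The matrix $R_0$ is invertible, because it is a nonzero element of the skew
subfield in Lemma~\ref{lem-lift}.

\begin{theorem}[Main theorem]\label{thm-main}
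Let $d>2n^2$. Let $\K$ be a skew field whose center contains a primitive
$d$-th root of unity $\omega$ and multiplicatively independent elements
$q,\gamma$. For every $n\times n$ linear matrix $A$ over $\K$, the rank of
$A(T)$ over $\K(z,\xi,\eta)$ is $d\cdot\nu(A)$.

In particular, let $\F$ be any field in which $d$ is invertible, and let
$q,\gamma$ be indeterminates. Then $T$, as a tuple over
$\F(\omega)(q,\gamma,z,\xi,\eta)$, is faithful for every $n\times n$ linear
matrix over $\F$.
\end{theorem}

\begin{proof}
Write $\nu=\nu(A)$. The matrix $A(T)$ has the same rank as
$(I\otimes R_0)A(T)=\sum_{i=0}^mA_i\otimes R_i$. This rank is at most $d\nu$
by Lemma~\ref{lem-shrunk}(a). It is a multiple of $d$ by
Lemma~\ref{lem-lift} and Fact~\ref{fact-skew}(b), since all the $d\times d$
blocks lie in one skew subfield. Setting $\xi=\eta=1$ and applying
Lemma~\ref{lem-approx} shows that it is at least
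\[
d\nu-2n\nu\ \ge\ d\nu-2n^2\ >\ d(\nu-1).
\]
So it equals $d\nu$. For the second statement, take
$\K=\F(\omega)(q,\gamma)$ and use Fact~\ref{fact-fr}.
\end{proof}

\begin{remark}
The $T_i$ are rational expressions in the two elements $X$ and $Y$. So
Theorem~\ref{thm-main} is again a reduction to two variables. In Cohn's
embedding the two variables are free. Here they satisfy $YX=\omega XY$ and
are themselves matrices. The price is that rank is preserved only up to a
size bound $n$ chosen in advance.
\end{remark}

\section{Hitting Sets and a Logspace Reduction for $\NCRANK$}\label{sec-hit}

We now replace the five parameters by constants. Put
\[
\Pi=\prod_{i=0}^m\prod_{j=1}^{2d-1}(1-\gamma^iq^j),\qquad
\tilde R_i=\Pi R_i,\qquad\delta=2d(m+1)(m+2d).
\]
By \eqref{eq-H} and \eqref{eq-lift}, both $\Pi$ and the entries of
$\tilde R_i$ are polynomials in $q,\gamma,z,\xi,\eta$ of total degree at most
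$\delta$. For a point $\alpha$ at which $\tilde R_0$ is invertible, let
$T(\alpha)$ be the tuple with entries
$\tilde R_0(\alpha)^{-1}\tilde R_i(\alpha)$.

\begin{theorem}\label{thm-list}
Let $\F$ be any field, let $d>2n^2$ be invertible in $\F$, and let $S$ be a
finite subset of an extension of $\F(\omega)$. Let $A$ be an $n\times n$
linear matrix over $\F$. Then $T(\alpha)$ is defined and faithful for $A$ for
all but a fraction $(n+1)d\delta/|S|$ of the points $\alpha\in S^5$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm-main}, $\sum_iA_i\otimes\tilde R_i$ has a nonzero minor of
order $d\cdot\ncrk(A)$, and none of larger order. Its product with
$\det\tilde R_0$ is a nonzero polynomial of degree at most $(n+1)d\delta$.
Every $\alpha$ at which this polynomial does not vanish is as required. Now
apply the Schwartz--Zippel lemma \cite{Sch80,Zi79}.
\end{proof}

Taking $|S|=(n+1)d\delta+1$ gives a list of $\poly(m,n)$ tuples, of dimension
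at most $2n^2+2$, that contains a faithful tuple for every $A$. We may take
$\omega$ and the elements of $S$ to be powers of one root of unity of order
$\poly(m,n)$. The list then depends only on $m$, $n$ and the characteristic.

Over $\Q$ and over finite fields, a root of unity of high degree can play the
role of an indeterminate. The list then collapses to one point, of larger
but still polynomial dimension.

\begin{theorem}\label{thm-point}
Let $\F$ be $\Q$ or a fixed finite field. Given $m$ and $n$ in unary, one can
compute in logspace matrices $Z_0,\ldots,Z_m\in\M_e(\F)$, with
$e=\poly(m,n)$ and $Z_0$ invertible, such that
\[
\rank\sum_{i=0}^mA_i\otimes Z_i=e\cdot\ncrk(A)
\]
for every $n\times n$ linear matrix $A$ over $\F$. Thus the single tuple
$(Z_0^{-1}Z_i)_{i=1}^m$ is faithful for all such $A$, and $\NCRANK$ is
logspace many-one reducible to ordinary rank.
\end{theorem}

The proof is in the appendix. In particular, $\SING$ is logspace equivalent
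to the singularity problem for scalar matrices, which over $\Q$ is complete
for $\mathsf{C_{=}L}$ \cite{ABO99}.

\section{The Reduction from $\RIT$ to Ordinary Rank}

The reduction from $\RIT$ in \cite{AJ24} first reduces the depth of the
formula, and this is where it needs an oracle. Depth reduction can be
avoided by writing the linear matrix of Hrube\v{s} and Wigderson \cite{HW15}
gate by gate.

Let $\Phi$ have size $s$. Give each node $g$ two unknowns $\iota_g$ and
$o_g$, with the intended meaning $o_g=\Phi_g\,\iota_g$. Impose the following
equations.
\[
\begin{array}{ll}
g\text{ a leaf labelled }\lambda: & o_g=\lambda\,\iota_g;\\
g=g_1+g_2: & \iota_{g_1}=\iota_g,\quad\iota_{g_2}=\iota_g,\quad o_g=o_{g_1}+o_{g_2};\\
g=g_1\times g_2: & \iota_{g_2}=\iota_g,\quad\iota_{g_1}=o_{g_2},\quad o_g=o_{g_1};\\
g=g_1^{-1}: & o_{g_1}=\iota_g,\quad o_g=\iota_{g_1}.
\end{array}
\]
There is one equation per node and one per edge. Adding the equation
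$o_{\mathrm{root}}=0$ gives a $2s\times2s$ linear matrix $A_\Phi$, which is
plainly computable in logspace.

\begin{lemma}\label{lem-formula}
Suppose that $\Phi$ is defined at a tuple $C$ from an $\F$-algebra
$\mathcal R$, and let $\mathcal M$ be a left $\mathcal R$-module. Projection
to the unknown $\iota_{\mathrm{root}}$ maps the kernel of $A_\Phi(C)$ on
$\mathcal M^{2s}$ bijectively onto the kernel of $\Phi(C)$ on $\mathcal M$.
\end{lemma}

The proof is a short induction, given in the appendix.

\begin{theorem}\label{thm-rit}
Consider correct rational formulas of size at most $s$ in $m$ variables.
\begin{enumerate}
\item Over any field there is an explicit list of $\poly(m,s)$ tuples, of
dimension at most $8s^2+2$ and with entries in a cyclotomic extension of
degree $\poly(m,s)$, with the following property. Every formula with
$\hat\Phi\ne0$ is defined and invertible at some tuple of the list.
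\item Over $\Q$ or a fixed finite field there is a single tuple over the
field itself, computable in $\NC^2$, at which every formula is defined. The
value there is invertible if $\hat\Phi\neq0$ and zero otherwise. Moreover,
$\RIT$ is logspace many-one reducible to singularity of scalar matrices.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem-formula} with $\mathcal R=\mathcal M$ the free skew
field. It shows that, for each node $g$, the matrix $A_{\Phi_g}$ has full
noncommutative rank if and only if $\hat\Phi_g\ne0$.

Let $C$ be a tuple of $e\times e$ matrices that is faithful for all the
$A_{\Phi_g}$. We show by induction that $\Phi_g(C)$ is defined, and that it is
invertible if $\hat\Phi_g\ne0$ and zero otherwise. It is defined because, in a
correct formula, the input of an inversion gate is nonzero, and so its value
at $C$ is invertible by induction. By faithfulness, the kernel of
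$A_{\Phi_g}(C)$ is trivial if $\hat\Phi_g\ne0$, and has dimension at least $e$
otherwise. By Lemma~\ref{lem-formula}, the same holds for the kernel of
$\Phi_g(C)$. This completes the induction.

For part 1, use Theorem~\ref{thm-list} with $n=2s$ and $|S|>s(n+1)d\delta$,
and take a union bound over the nodes. For part 2, use the tuple of
Theorem~\ref{thm-point} with $n=2s$. The reduction maps $\Phi$ to $A_\Phi$ and
then applies Theorem~\ref{thm-point}.
\end{proof}

\section{Reduction from Partially Commutative Rank to Ordinary Rank}

Let $A=A_0+\sum_{j=1}^k\sum_{i=1}^mA_{j,i}x_{j,i}$ be an $n\times n$ linear
matrix over $\F$ in $k$ groups of variables. A \emph{substitution} $C$
consists of an extension $\E$ of $\F$ and tuples $C^{(j)}\in\M_{d_j}(\E)^m$
for $1\le j\le k$. We obtain $A(C)$ by replacing $x_{j,i}$ with
\[
I_{d_1}\otimes\cdots\otimes C^{(j)}_i\otimes\cdots\otimes I_{d_k}.
\]
The \emph{normalized rank} of $A$ at $C$ is $\rank A(C)/(d_1\cdots d_k)$.

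\begin{definition}
The \emph{partially commutative rank} $\pcrk(A)$ is the supremum of the
normalized rank over all substitutions.
\end{definition}

Fix $d>2n^2$ invertible in $\F$. Let $T^{(j)}$ be a copy of $T$ with its own
indeterminates $z_j,\xi_j,\eta_j$. The indeterminates $q,\gamma$ are shared by
all the copies. Write $\bar T=(T^{(1)},\ldots,T^{(k)})$. The next lemma is
where we need skew coefficients. Once the other groups have been substituted,
$A$ is a large matrix over a field, but it is still only $n\times n$ over a
skew field. So $d$ does not have to grow from one group to the next.

\begin{lemma}\label{lem-pc}
Over any field, $\pcrk(A)$ is an integer and
$\rank A(\bar T)=d^k\cdot\pcrk(A)$.
\end{lemma}

\begin{proof}
Since $\bar T$ is a substitution, it is enough to show that the normalized
rank at $\bar T$ is an integer, and that it is at least the normalized rank
at any other substitution $C$.

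We may assume that no $d_j$ is divisible by the characteristic. Indeed, in
characteristic $p>0$, replace each $C_i^{(j)}$ by the direct sum of $pl$
copies of itself and a $1\times1$ zero matrix. The new evaluation has
$(pl)^k$ copies of $A(C)$ as a direct summand. So its normalized rank is at
least $\prod_j\frac{pld_j}{pld_j+1}$ times the old one, and we can let $l$
tend to infinity.

Let $\E_0=\overline{\E}(q,\gamma)$, where $\overline\E$ is an algebraic
closure of the field of $C$. Replace the matrices of each $C^{(j)}$ by their
lifts \eqref{eq-lift}, using a fresh pair of indeterminates for each $j$. By
Lemma~\ref{lem-lift} and Fact~\ref{fact-skew}(a), the rank does not decrease.

Now, for $j=1,\ldots,k$ in turn, replace the lifted $C^{(j)}$ by $T^{(j)}$.
Consider step $j$. Let $e$ be the product of the current dimensions of the
other groups. Let $\E_1$ be obtained from $\E_0$ by adjoining the
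indeterminates of the other groups.

We claim that the matrices of the other groups lie in a skew subfield $\K$ of
$\M_e(\E_1)$ that contains the scalars $\E_0$. Start from the commutative
field $\E_0(z_1,\ldots,z_{j-1})$. Every matrix in another group is a lift of a
matrix over this field, or a quotient of two such lifts. Add the groups
$l\neq j$ one at a time. If $\K'\subseteq\M_{e'}(\E')$ is the skew field built
so far and group $l$ has dimension $d'$, then Lemma~\ref{lem-lift} and
Fact~\ref{fact-skew}(b) give a skew subfield of
\[
\M_{d'}(\K'(\xi,\eta))\subseteq\M_{d'e'}(\E'(\xi,\eta))
\]
that contains $\K'$ and the matrices of group $l$. Here $\xi,\eta$ are the
lifting indeterminates of group $l$. This proves the claim. The order of the
tensor factors is immaterial, since changing it only permutes rows and
columns.

After the other groups are substituted, $A$ becomes an $n\times n$ linear
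matrix $A'$ over $\K$ in the variables of group $j$. The matrices $P,Q$ of
Lemma~\ref{lem-shrunk}(a) are invertible over $\E_1$, and the zero block they
produce persists under any substitution for group $j$. So the normalized rank
before step $j$ is at most $\nu(A')$. After step $j$, the rank over
$\K(z_j,\xi_j,\eta_j)$ is $d\,\nu(A')$ by Theorem~\ref{thm-main}. By
Fact~\ref{fact-skew}(b), the rank over $\E_1(z_j,\xi_j,\eta_j)$ is then
$ed\,\nu(A')$, so the normalized rank is exactly $\nu(A')$.

Thus no step decreases the normalized rank, and each step ends with an
integer. After step $k$ we have reached $\bar T$.
\end{proof}

\begin{remark}
In characteristic zero, \cite{ACM24b} defines the rank over the universal
skew field of fractions constructed in \cite{KVV20}. A square linear matrix
is invertible over that skew field if and only if it is invertible under
some substitution \cite{KVV20}. The two definitions therefore agree. Indeed,
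the construction above puts all of $\bar T$ in one skew field. So $A$ has a
submatrix of order $\pcrk(A)$ that is invertible at $\bar T$. By the
definition of $\pcrk$, no larger submatrix is invertible under any
substitution.
\end{remark}

The minors of $A(\bar T)$ have degree exponential in $k$. Searching a grid on
which a minor is guaranteed not to vanish would put $k^2$ in the exponent of
the running time. We avoid this because we know that the rank is a multiple
of $d^k$, so an approximation is enough.

\begin{lemma}\label{lem-mult}
Let $B$ be a matrix of rank $r$ whose entries are polynomials of degree at
most $\Delta$ in $v$ commuting variables over a field. Let $S$ be a finite
subset of that field. The average of $\rank B(\alpha)$ over $\alpha\in S^v$ is
at least $r(1-\Delta/|S|)$.
\end{lemma}

\begin{proof}
Let $f$ be a nonzero minor of order $r$, so that $\deg f\le r\Delta$. If
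$\rank B(\alpha)=r-c$, then constant column operations make $c$ columns of the
corresponding submatrix vanish at $\alpha$. So $f$ vanishes at $\alpha$ with
multiplicity at least $c$. By the multiplicity Schwartz--Zippel lemma
\cite{DKSS13}, the multiplicities of $f$ at the points of $S^v$ sum to at most
$\deg f\cdot|S|^{v-1}$.
\end{proof}

A \emph{weighted $k$-tape automaton} with $n$ states consists of vectors
$a,b\in\F^n$ and an $n\times n$ matrix $N=\sum_{j,i}N_{j,i}x_{j,i}$. It
computes the series $\sum_{l\ge0}a^{\mathsf T}N^lb$, in which variables from
different groups commute. Two automata are \emph{equivalent} if they compute
the same series.

\begin{theorem}\label{thm-pc}
Let $\F$ be $\Q$ or a fixed finite field. The following can be done
deterministically in time $(kmn)^{O(k)}$ times a polynomial in the bit length
of the coefficients, and in $\NC$ when $k$ is fixed.
\begin{enumerate}
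\item Computing $\pcrk(A)$ for an $n\times n$ linear matrix $A$ in $k$ groups
of $m$ variables.
\item Testing equivalence of weighted $k$-tape automata with $n$ states and
$m$ letters per tape.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\ell=3$ in characteristic $2$, and $\ell=2$ otherwise. Let $d$ be the
least power of $\ell$ greater than $2n^2$, and put $\rho=\pcrk(A)$. Define
\[
B=(I_n\otimes\tilde R_0^{(1)}\otimes\cdots\otimes\tilde R_0^{(k)})\,A(\bar T).
\]
The inverses cancel, so $B$ is a sum of tensor products of coefficient
matrices of $A$ with matrices $\tilde R_i^{(j)}$. Its entries are polynomials
of degree at most $k\delta$ in $v=3k+2$ variables. By Lemma~\ref{lem-pc} its
rank is $\rho d^k$, for every choice of the primitive root $\omega$.

Let $M$ be the least power of $\ell$ greater than $nk\delta$. Let $\Gamma$ be
the companion matrix of the $M$-th cyclotomic polynomial over $\F$, and let
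$M'$ be its dimension. For $c\in(\Z/M\Z)^v$, let $B_c$ be the matrix over $\F$
obtained from $B$ by replacing $\omega$ with $\Gamma^{M/d}$ and the $v$
variables with $\Gamma^{c_1},\ldots,\Gamma^{c_v}$.

Over $\overline\F$ the matrix $\Gamma$ is diagonalizable, and its eigenvalues
are the primitive $M$-th roots of unity $\zeta$. So $\rank B_c$ is the sum,
over all $\zeta$, of the ranks of $B(\zeta^{c_1},\ldots,\zeta^{c_v})$ with
$\omega=\zeta^{M/d}$. Each of these ranks is at most $\rho d^k$. For each
$\zeta$, Lemma~\ref{lem-mult} shows that their average over $c$ is at least
$\rho d^k(1-k\delta/M)>(\rho-1)d^k$. Therefore
\[
\rho=\Big\lceil\max_c\frac{\rank B_c}{M'd^k}\Big\rceil .
\]
There are $M^{3k+2}=(kmn)^{O(k)}$ matrices $B_c$, each of order $nd^kM'$. Their
entries are obtained by iterated sums and products of polynomial length. All
the ranks can be computed in parallel. This proves part 1.

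For part 2, take the direct sum of the two automata and change the sign of one
initial vector. It then suffices to test whether a single automaton $(a,N,b)$
computes zero. Denote its number of states again by $n$, and put
\[
A=\begin{pmatrix}I-N&b\\a^{\mathsf T}&0\end{pmatrix}.
\]
Let $C$ be a substitution of total dimension $e$, and let $\epsilon$ be an
indeterminate. Taking a Schur complement over Laurent series in $\epsilon$
gives
\[
\rank A(\epsilon C)=ne+\rank\sum_{l\ge0}\epsilon^l\,(a^{\mathsf T}N^lb)(C).
\]
If the series is zero, then $\rank A(C)\le\rank A(\epsilon C)=ne$ for every
$C$. Hence $\pcrk(A)\le n$.

Conversely, suppose that $a^{\mathsf T}N^lb\ne0$. Let $C_i^{(j)}$ be left
multiplication by $x_{j,i}$ on the free algebra of group $j$, taken modulo
words of length greater than $l$. Then $(a^{\mathsf T}N^lb)(C)$ does not
annihilate $1\otimes\cdots\otimes1$. So the substitution $\epsilon C$ shows
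that $\pcrk(A)>n$. Part 1 distinguishes the two cases.
\end{proof}

\paragraph{Concluding Remarks.}
We have shown that one explicit substitution of dimension $O(n^2)$ preserves
noncommutative rank over every field, and that its tensor powers preserve
partially commutative rank. Generic matrices of dimension about $n$ already
suffice \cite{DM17}. We do not know a polynomial-size explicit hitting set of
dimension $O(n)$. Our proof would give one if the loss $2n$ in
Lemma~\ref{lem-key} could be replaced by a constant for some explicit family
of matrices. We have made no attempt to optimize the length of the lists, or
the dimension in Theorem~\ref{thm-point}. Finally, for $m=1$ the bound of
Theorem~\ref{thm-pc} has the same form as the cost of interpolating a symbolic
determinant in $k$ commuting variables. A bound polynomial in $k$ would
derandomize Edmonds' problem.

\appendix

\begin{center}
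\LARGE{Appendix}
\end{center}

\section{Deferred Proofs}

\paragraph{Proof of Lemma~\ref{lem-shrunk}}

\begin{proof}
(a) Let $U$ maximize $\df$. Choose a basis of the domain that extends a basis
of $U$, and a basis of the codomain that extends a basis of $\cA U$. In these
bases every $A_i$ has a zero block of size $(n-\dim\cA U)\times\dim U$. The two
sides add up to $n+\df(U)=2n-\nu(A)$.

(b) We have $\cA(U+U')=\cA U+\cA U'$ and
$\cA(U\cap U')\subseteq\cA U\cap\cA U'$. Hence
\[
\df(U+U')+\df(U\cap U')\ge\df(U)+\df(U').
\]
Let $c$ be the maximum of $\df$ over the subspaces of a given space
$W\le\K^n$. By the inequality, the subspaces of $W$ that attain $c$ are closed
under intersection. So there is a least one, say $U^*$. If $c>0$ then
$U^*\ne0$, and we can choose a hyperplane of $W$ that does not contain $U^*$.
The maximum of $\df$ inside this hyperplane is at most $c-1$.

Start from $W=\K^n$, where $c=n-\nu(A)$. After at most $n-\nu(A)$ such steps we
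reach a space of dimension at least $\nu(A)$ that contains no shrunk subspace.
Any of its subspaces of dimension $\nu(A)$ will do.
\end{proof}

\paragraph{Proof of Fact~\ref{fact-skew}}

\begin{proof}
(a) Suppose that the matrix is singular. It then has a nonzero kernel vector,
which we may take to be polynomial after multiplying on the right by a common
denominator. The lowest coefficient of the matrix, applied to the lowest
coefficient of the vector, is nonzero. So the product is nonzero, a
contradiction. For the second statement, translate the point to the origin and
apply the first statement to a largest submatrix that is invertible there.

(b) Gaussian elimination over $\K'$ brings the matrix to the form
$I_r\oplus0$. The transforming matrices remain invertible over $\K$, and
$I_r\oplus0$ has rank $er$ over $\K$. Next, a nonzero element of
$\K'[\bar z]\subseteq\M_e(\K[\bar z])$ has an invertible lowest coefficient. By
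(a) it is invertible in $\M_e(\K(\bar z))$. The universal property of Ore
localization now extends the inclusion to $\K'(\bar z)$.
\end{proof}

\paragraph{Proof of Lemma~\ref{lem-lift}}

\begin{proof}
The nonzero entries of $X^eY^j$ are
$(X^eY^j)[a,a+j]=\xi^e\eta^j\omega^{ae}$. Hence
\begin{equation}\label{eq-entry}
B^\uparrow[a,a+j]=\frac{\eta^j}{d}\sum_{e,c=0}^{d-1}\xi^e\omega^{(a-c)e}B[c,c+j],
\qquad0\le j<d.
\end{equation}
At $\xi=\eta=1$ the sum over $e$ vanishes unless $c=a$, and we recover
$B[a,a+j]$.

Let $\mathcal R$ be the ring generated by $X$, $Y$ and the scalar matrices over
$\K'$. It contains all lifts. Since $YX=\omega XY$, every element of
$\mathcal R$ has the form $\sum_{e,j\ge0}c_{ej}X^eY^j$ with $c_{ej}\in\K'$. The
coefficient of $\xi^e\eta^j$ in this element is $c_{ej}$ times an invertible
matrix. So the $c_{ej}$ are uniquely determined, and by
Fact~\ref{fact-skew}(a) every nonzero element of $\mathcal R$ is invertible in
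$\M_d(\K'(\xi,\eta))$.

The uniqueness shows that $\mathcal R$ is the skew polynomial ring in $Y$ over
$\K'[X]$, twisted by the automorphism $X\mapsto\omega X$. It is therefore a
Noetherian domain, and hence an Ore domain \cite{Co06}. By the universal
property, its skew field of fractions embeds in $\M_d(\K'(\xi,\eta))$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm-point}}

\begin{proof}
Let $\ell=3$ in characteristic $2$, and $\ell=2$ otherwise. Let $d$ be the
least power of $\ell$ greater than $2n^2$, and put $b=nd\delta+1$. Put
$\kappa=2$ if $\F=\Q$, and $\kappa=|\F|^2$ if $\F$ is finite. Let $M$ be the
least power of $\ell$ with $M\ge\kappa db^5$. Let $\zeta$ be any primitive
$M$-th root of unity, and put $\omega=\zeta^{M/d}$.

We first check that the degree $o=[\F(\zeta):\F]$ is at least $M/\kappa$. Over
$\Q$ we have $o=M/2$. Over a finite field, $M$ divides $\kappa^o-1$. Here
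$\ell$ divides $\kappa-1$, and $4$ divides $\kappa-1$ when $\ell=2$. By lifting
the exponent, $\kappa^o-1$ and $(\kappa-1)o$ are divisible by the same power of
$\ell$. So $M\le\kappa o$. In both cases it follows that
$[\F(\zeta):\F(\omega)]\ge o/d\ge b^5$.

Now specialize
\[
(q,\gamma,z,\xi,\eta)\mapsto(\zeta,\zeta^b,\zeta^{b^2},\zeta^{b^3},\zeta^{b^4}).
\]
A nonzero polynomial over $\F(\omega)$ of total degree less than $b$ becomes a
nonzero univariate polynomial of degree less than $b^5$, evaluated at $\zeta$.
So its value is nonzero. This applies to $\Pi$, and to every nonzero minor of
$\sum_iA_i\otimes\tilde R_i$, for every $n\times n$ linear matrix $A$ over
$\F$. Hence the specialized matrices $R_i(\zeta)$ are defined, and
Theorem~\ref{thm-main} gives
\begin{equation}\label{eq-zeta}
\rank\sum_{i=0}^mA_i\otimes R_i(\zeta)=d\cdot\ncrk(A).
\end{equation}

If $x^M=1$ and $x\ne1$, then $(1-x)^{-1}=-\frac1M\sum_{l=0}^{M-1}l\,x^l$. Apply
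this to the denominators in \eqref{eq-H}, and use \eqref{eq-entry}. Each entry
of $dM\cdot R_i(\zeta)$ becomes a sum of $d^2M$ terms of the form
$-l\zeta^c$. The integers $l$ and $c$ lie between $0$ and $M-1$, are computable
in logspace, and do not depend on the choice of $\zeta$.

Let $\Gamma$ be the companion matrix of the $M$-th cyclotomic polynomial
$\sum_{j<\ell}x^{jM/\ell}$. Its dimension is $M'=M-M/\ell$. Define $Z_i$ by
replacing $\zeta$ with $\Gamma$ in these sums. The entries of $\Gamma^c$ lie in
$\{0,1,-1\}$, and they can be read off by reducing one monomial modulo $x^M-1$
and then modulo the cyclotomic polynomial. So $Z_i$ is computable in logspace.
Its dimension is $e=dM'=\poly(m,n)$.

Diagonalizing $\Gamma$ over $\overline\F$ shows that $\sum_iA_i\otimes Z_i$ is
similar to the direct sum of the matrices $dM\sum_iA_i\otimes R_i(\zeta)$ over
all $M'$ primitive roots $\zeta$. Since $dM\ne0$ in $\F$, \eqref{eq-zeta} shows
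that its rank is $e\cdot\ncrk(A)$. Taking for $A$ the constant $1\times1$
matrix $1$ shows that $Z_0$ is invertible. The reduction outputs
$\sum_iA_i\otimes Z_i$, and it multiplies any rank threshold by $e$.
\end{proof}

\paragraph{Proof of Lemma~\ref{lem-formula}}

\begin{proof}
We show the following by induction on $g$. For each value of
$\iota_g\in\mathcal M$, the equations belonging to the nodes of $\Phi_g$ have
exactly one solution, and in it $o_g=\Phi_g(C)\iota_g$.

This is clear for a leaf. At a sum gate, $\iota_g$ determines $\iota_{g_1}$ and
$\iota_{g_2}$, and we apply the induction hypothesis to both children. At a
product gate, $\iota_g$ determines $\iota_{g_2}$ and hence $o_{g_2}$. This in
turn determines $\iota_{g_1}$, and
$o_g=\Phi_{g_1}(C)\Phi_{g_2}(C)\iota_g$. At an inversion gate, the equations
reduce to $\Phi_{g_1}(C)\iota_{g_1}=\iota_g$ and $o_g=\iota_{g_1}$. Since
$\Phi_{g_1}(C)$ is invertible, they have a unique solution, and it has
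$o_g=\Phi_{g_1}(C)^{-1}\iota_g$.

The remaining equation $o_{\mathrm{root}}=0$ therefore says exactly that
$\Phi(C)\iota_{\mathrm{root}}=0$.
\end{proof}

\end{document}
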